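\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\oo}{\otimes}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Cr}{\mathrm{Cr}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Twisted forms of the free field and rational surfaces}
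\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the twisted forms of the free skew field on two generators over a perfect field $k$, that is, the skew fields which become matrix rings over the free field after extension of scalars to $\bar k$. They correspond bijectively to pairs consisting of a birational class of geometrically rational surfaces over $k$ and an element of the Brauer group of $k$. The outer automorphism group of a form is the group of birational transformations of its surface. As an application we obtain a skew field over $\QQ$ which is not free, although it becomes free over a quadratic field, over a cubic field and at every place of $\QQ$. The same method classifies outer actions of finite groups on matrix rings over the free field.
\end{abstract}

\section{Introduction}

We study the free field $D_k$ on two generators $x,y$ over a field $k$, introduced by Amitsur \cite{Am} and Cohn \cite{Co}. It is the universal skew field of fractions of the free algebra $k\langle x,y\rangle$. Our problem is to find all its forms: the skew fields $E$ over $k$ such that $E\oo_k\bar k$ is a matrix ring over $D_{\bar k}$. With no generators in place of two, the answer to this problem is the Brauer group. With one generator it is given by conics and central simple algebras over their function fields. We know of no earlier classification for two generators, where the free field is first noncommutative.

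For polynomial objects of rank two there are no surprises. The algebras $k\langle x,y\rangle$ and $k[s,t]$ have the same automorphism group \cite{Cz,ML}, and the affine plane has no nontrivial separable forms \cite{Ka}. The field $k(s,t)$, on the contrary, has many forms. They are the function fields of geometrically rational surfaces, whose birational theory is due to Manin and Iskovskikh \cite{Ma,Is}.

A link between the free field and the plane was found by Usnich \cite{Us}. Confirming a conjecture of Kontsevich, he showed that the Cremona group acts by outer automorphisms on a localization of $k\langle x,y\rangle$. On the quasi-classical level, Makar-Limanov and Shestakov \cite{MS} identified the automorphism group of the free Poisson field of rank two with the Cremona group. We show that the whole birational geometry of rational surfaces over $k$ is reproduced by the forms of $D_k$, and that the only additional invariant is a Brauer class.

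\begin{theorem}\label{main}
Let $k$ be a perfect field. To every form $E$ of $D_k$ one can attach a birational class $S(E)$ of geometrically rational surfaces over $k$ and a class $\beta(E)\in\Br(k)$, so that
$$E\longmapsto (S(E),\beta(E))$$
is a bijection from the isomorphism classes of forms which are skew fields onto the set of all such pairs. The free field $D_k$ corresponds to $(\PP^2,0)$.

Moreover, $\Out_k(E)\cong\Bir_k(S(E))$ for every form $E$.
\end{theorem}

Here $\Out_k(E)$ is the group of $k$-automorphisms of $E$ modulo the inner ones, and $\Bir_k(S)=\Aut(k(S)/k)$.

The difficulty is that a noncommutative skew field has no commutative quotient, so it is not clear where the surface should come from. We extract it from double derivations modulo inner ones. (Derivations with values in bimodules were applied to free algebras and skew fields in \cite{DL,Sc}.) When one of the two tensor factors degenerates to a commutative field, double derivations turn into the non-free projective module of Ojanguren and Sridharan \cite{OS}. This module extends to a sheaf on the projective plane, as was observed for quaternions in \cite{KPS}. The symmetry group of this sheaf maps onto both the automorphism group of the free field and the Cremona group, and it is to this group that we apply Galois descent.

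Section~\ref{def} contains the definitions and the properties of the sheaf. In Section~\ref{str} we describe its symmetry group by two exact sequences. Theorem~\ref{main} is deduced from them in Section~\ref{desc}. In Section~\ref{appl} we apply the result to finite fields, to the local-global question for freeness, and to finite group actions.

\section{Free fields, their forms and the Ojanguren--Sridharan sheaf}\label{def}

A square matrix of size $m$ is {\it full} if it is not a product of an $m\times(m-1)$ and an $(m-1)\times m$ matrix. Let $\Phi$ be the free group on $u,v$, with a bi-invariant total order such that $u,v>1$. For a ring $R$ we denote by $R((\Phi))$ the Malcev--Neumann ring of series $\sum r_w w$ with well-ordered support, where $\Phi$ commutes with $R$. If the support of $z$ consists of elements $>1$, then $1+z$ is invertible. If $R$ is a field, then $R((\Phi))$ is a skew field.

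We use the following facts from \cite{Co,Le}, valid for every field $k$.

\medskip
(I) Every homomorphism from $k\langle x,y\rangle$ to a ring which makes all full matrices invertible extends uniquely to $D_k$. The centre of $D_k$ is $k$, and $D_k\oo_k k'=D_{k'}$ for algebraic extensions $k'/k$.

(II) $D_k$ is also the universal skew field of fractions of the group algebra of the free group on $x,y$. So automorphisms of the free algebra and of the free group extend to $D_k$, and so does the anti-automorphism fixing $x,y$.

(III) (Lewin) Every full matrix over $k\langle u,v\rangle$ is invertible over $k((\Phi))$.
\medskip

From now on $k$ is perfect, and we write
$$F=\bar k,\quad \Gamma=\mathrm{Gal}(F/k),\quad D=D_F,\quad K=F(s,t),\quad \Cr=\Aut(K/F).$$
Tensor products with $D$ or $M_n(D)$ are taken over $F$, and their automorphisms are $F$-linear unless we say otherwise.

\begin{definition}
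A {\it form} of $D_k$ of {\it degree} $n$ is a $k$-algebra $E$ such that $E\oo_kF\cong M_n(D)$ as $F$-algebras.
\end{definition}

By faithful flatness a form is simple artinian with centre $k$. Hence it is a matrix ring over a unique skew field, which is again a form.

\medskip
{\bf Example.} Let $k=\mathbb R$. Compose complex conjugation with the substitution $x\mapsto-x^{-1}$, $y\mapsto y$. This is a semilinear automorphism of $D$ of order two, and its invariants are a form $E$ of degree one. It contains the function field of the conic without real points, so $-1$ is a sum of squares in $E$. On the other hand $D_{\mathbb R}$ embeds in the ordered skew field $\mathbb R((\Phi))$. Thus $E$ is not free.
\medskip

If $F'$ is a finitely generated field extension of $F$, then $D\oo F'$ is a noetherian domain. Indeed, it is noetherian by the Hilbert basis theorem. Two nonzero elements with product zero would lie in $D\oo B$ for a finitely generated subalgebra $B\subset F'$, and would remain nonzero in $D$ at a general $F$-point of $B$. So modules over $D\oo F'$ have a rank, and {\it a nonzero homomorphism between projective modules of rank one is injective}.

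Let $W=F^3$, let $\PP^2$ be the space of lines in $W$, and let $Q=(W\oo\OO)/\OO(-1)$. Take $a,b\in D$ with $ab\ne ba$. The column $\eta=(1,a,b)^T\in D\oo W$ is a section of $D\oo Q$.

\begin{definition}
The sheaf $\EE_\eta$ of right $D\oo\OO$-modules on $\PP^2$ is defined by the sequence
\begin{equation}\label{res}
0\to D\oo\OO(-1)\stackrel{\eta}{\longrightarrow}D\oo Q(-1)\to\EE_\eta\to0 .
\end{equation}
For a point $z$ of $\PP^2$ with values in a commutative $F$-algebra $B$, we write $\EE_\eta(z)$ for the $D\oo B$-module $z^*\EE_\eta$.
\end{definition}

\begin{lemma}\label{chi}
The sequence (\ref{res}) is locally split exact. Let $X$ be a smooth projective surface over $F$, $h:X\to\PP^2$ a morphism and $\MM$ a line bundle on $X$. Then
$$\chi_D(h^*\EE_\eta\oo\MM)=\chi(\MM)-\deg h .$$
Here $\chi_D$ is computed with dimensions over $D$, and $\deg h=0$ if $h$ is not dominant.
\end{lemma}

\begin{proof}
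On the chart of points $(1:s:t)$ the map $\eta$ is left multiplication by the column $(a-s,\,b-t)^T$. It has a left inverse because
$$(a-s)(b-t)-(b-t)(a-s)=ab-ba\in D^* .$$
This is the observation of \cite{OS}. On the other two charts we replace $\eta$ by $\eta a^{-1}$ and $\eta b^{-1}$, whose two entries different from $1$ again do not commute.

A nonzero section of $Q$ vanishes at one point $z$, and its Koszul complex gives $[Q(-1)]-[\OO(-1)]=[\OO]-[\OO_z]$ in $K_0(\PP^2)$. The formula follows by pulling back (\ref{res}) and applying the Riemann--Roch theorem.
\end{proof}

In particular, the fibre of $h^*\EE_\eta$ at any scheme point of $X$ is projective of rank one. Also, $h^*\EE_\eta$ is locally a direct summand of a free $\OO_X$-module of infinite rank. Hence it has the following property.

\medskip
(H) A rational section of $h^*\EE_\eta$ is regular on an open set $U$ as soon as it is regular at the generic point of every curve in $U$.

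\begin{proposition}\label{rigid}
Let $X$ be a smooth projective surface, and let $\pi,h:X\to\PP^2$ be morphisms with $\pi$ birational. Suppose that the generic fibres of $\FF=\pi^*\EE_\eta$ and $\FF'=h^*\EE_{\eta'}$ are isomorphic over $D\oo F(X)$. Then $h$ is birational and $\FF\cong\FF'$.
\end{proposition}

\begin{proof}
Let $f$ be an isomorphism of the generic fibres. Consider an irreducible curve $Y\subset X$, a uniformizer $\tau$ of its local ring, and the stalks $\FF_Y,\FF'_Y$ at its generic point. Since $\FF_Y$ is finitely generated and $\bigcap_j\tau^j\FF'_Y=0$, there is a least integer $m_Y$ such that $f_Y=\tau^{m_Y}f$ maps $\FF_Y$ into $\FF'_Y$. Modulo $\tau$ the map $f_Y$ is a nonzero homomorphism of projective modules of rank one over $D\oo F(Y)$, so it is injective.

Given $q'\in\FF'_Y$, write $\tau^jq'=f_Y(q)$ with $q\in\FF_Y$ and $j\ge0$ minimal. If $j>0$, then $q\in\tau\FF_Y$ by this injectivity, contrary to minimality. Thus $f_Y$ is bijective.

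Both $f$ and $f^{-1}$ are regular on a dense open set, so $m_Y=0$ for almost all $Y$. Put $\LL=\OO_X(-\sum m_YY)$. By (H), $f$ gives an isomorphism $\FF\oo\LL\cong\FF'$. Lemma~\ref{chi} now yields
$$\chi(\LL\oo\MM)-1=\chi(\MM)-\deg h$$
for every line bundle $\MM$. By Riemann--Roch, $\chi(\LL\oo\MM)-\chi(\MM)$ equals $\LL\cdot\MM$ plus a number independent of $\MM$. So $\LL$ is numerically trivial, and therefore trivial, since $X$ is rational. It follows that $\deg h=1$.
\end{proof}

\section{Structure of the symmetry group of the sheaf}\label{str}

Put $\xi=(1,x,y)^T$ and $p=(1,s,t)^T$, and regard $p$ also as the generic point of $\PP^2$. Let $R=D\oo K$ and $P=\EE_\xi(p)$. As a right $R$-module, $P\cong R^3/(\xi R+pR)$.

Let $O\supset F$ be a discrete valuation ring with fraction field $K$. Every $z\in\PP^2(K)$ extends uniquely to a point $z_O\in\PP^2(O)$, and we obtain a lattice $P_O=\EE_\xi(p_O)\subset P$. The rows of length $n$ with entries in $P$ form a right $M_n(D)\oo K$-module $P^n$.

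\begin{definition}
The group $\GG_n$ consists of the additive bijections $f:P^n\to P^n$ for which there are $\phi\in\Aut M_n(D)$ and $g\in\Cr$ such that
$$f(q\cdot z)=f(q)\cdot(\phi\oo g)(z),\qquad f(P_O^n)=P_{gO}^n$$
for all $q\in P^n$, $z\in M_n(D)\oo K$ and all $O$. We call $(\phi,g)$ the {\it type} of $f$.
\end{definition}

The type is determined by $f$, since $P^n$ is a faithful module over the simple ring $M_n(D)\oo K$. For $U\in\GL_n(D)$ the map $r(U):q\mapsto qU^{-1}$ has type $(\Ad U,1)$, and $r$ is an injective homomorphism. The aim of this section is to show that every $\phi$ and every $g$ occur in a type, and to find the two kernels.

First we make one copy of $D$ degenerate to $K$. A full matrix over $F\langle x,y\rangle$ stays full over $K\langle x,y\rangle$, because a factorization over $K$ can be specialized to one over $F$. So (I)--(III) give an $F$-linear anti-homomorphism
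$$\iota:D\to K((\Phi)),\qquad \iota(x)=s+u,\quad \iota(y)=t+v .$$
Let $V\subset D$ be the subring of those $z$ for which $\iota(z)$ is supported on elements $\ge1$. The constant term of $\iota(z)$ defines a homomorphism $\rho:V\to K$. If $\rho(z)\ne0$, then $z^{-1}\in V$. Conjugation in $K((\Phi))$ fixes $K$ and preserves the set of series supported on elements $>1$. Hence $V$ and $\rho$ are invariant under inner automorphisms of $D$.

\begin{lemma}\label{phi}
For every $\phi\in\Aut D$ there is an element of $\GG_1$ of type $(\phi,g)$ for some $g$. If $\phi x,\phi y\in V$, one can take $g$ with $gs=\rho(\phi x)$ and $gt=\rho(\phi y)$.
\end{lemma}

\begin{proof}
Let $M$ be a $D$-bimodule on which $F$ acts centrally. A matrix over the square-zero extension $D\oplus M$ is invertible as soon as its image over $D$ is. So by (I) an $F$-derivation $D\to M$ can take arbitrary values on $x,y$, and is determined by them. The same is then true for $x'=\phi x$ and $y'=\phi y$. Computing derivations modulo inner ones in both ways, we get an isomorphism
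\begin{equation}\label{h1}
M^2/\{([x,m],[y,m])\}\;\cong\;M^2/\{([x',m],[y',m])\},
\end{equation}
which commutes with all bimodule endomorphisms of $M$.

The ring $\widehat R=R((\Phi))$ contains $D$ and $K((\Phi))$ as commuting subrings. Take $M=\widehat R$ with the bimodule structure $a\cdot m\cdot b=a\,\iota(b)\,m$. Right multiplications are bimodule endomorphisms. With $\xi'=(1,x',y')^T$, we can rewrite (\ref{h1}) as an isomorphism of right $\widehat R$-modules
\begin{equation}\label{h2}
\widehat R^3/(\xi\widehat R+\iota(\xi)\widehat R)\;\cong\;\widehat R^3/(\xi'\widehat R+\iota(\xi')\widehat R).
\end{equation}

Choose $w\in\Phi$ such that the column $\iota(\xi')w$ is supported on elements $\ge1$ and has a nonzero constant term $p'\in K^3$. The $3\times2$ matrix $Z=(\xi',\iota(\xi')w)$ has constant term $Z_0=(\xi',p')$. By Lemma~\ref{chi}, $Z_0$ has a left inverse $Y_0$ over $R$, and its cokernel is isomorphic to $P'=\EE_{\xi'}(p')$. Now
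$$Z=\bigl(1+(Z-Z_0)Y_0\bigr)Z_0,$$
and the first factor is invertible. So the right side of (\ref{h2}) is isomorphic to $P'\oo_R\widehat R$. In the same way the left side is isomorphic to $P\oo_R\widehat R$.

Write $P\cong eR^3$ and $P'\cong e'R^3$ with idempotent matrices $e,e'$ over $R$. We have obtained series $A\in e'M_3(\widehat R)e$ and $B\in eM_3(\widehat R)e'$ with $BA=e$ and $AB=e'$. Their lowest coefficients are nonzero homomorphisms $A_0:P\to P'$ and $B_0:P'\to P$. These are injective, so $B_0A_0$ and $A_0B_0$ are nonzero, and are the lowest coefficients of $BA$ and $AB$. Hence $B_0A_0=e$ and $A_0B_0=e'$, that is, $P\cong P'$.

The point $p'\in\PP^2(K)$ is a rational map from $\PP^2$ to itself. Resolve it by morphisms $\pi,h:X\to\PP^2$ with $\pi$ birational. The generic fibres of $\pi^*\EE_\xi$ and $h^*\EE_{\xi'}$ are $P$ and $P'$. By Proposition~\ref{rigid}, $h$ is birational, so $p'=(1:gs:gt)$ for some $g\in\Cr$. The same proposition gives an isomorphism $P'\to P$ which takes $\EE_{\xi'}(p'_O)$ onto $P_O$ for every $O$.

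On the other hand, $\phi\oo g$ induces a semilinear bijection $P\to P'$ which takes $P_O$ onto $\EE_{\xi'}(p'_{gO})$. The composite of the two maps has type $(\phi,g)$. If $x',y'\in V$, then $w=1$ and $p'=(1,\rho(x'),\rho(y'))^T$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{inner}
An element $f\in\GG_1$ of type $(\phi,1)$ lies in $r(D^*)$.
\end{lemma}

\begin{proof}
By (H), $f$ is an $\OO$-linear and $\phi$-semilinear automorphism of the sheaf $\EE_\xi$. On $\PP^2$ we have $\mathrm{Ext}^1(Q,\OO)=0$ and $\mathrm{End}(Q)=F$. So $f$ lifts through (\ref{res}) to a map of $D\oo Q(-1)$ of the shape $d\oo q\mapsto a\phi(d)\oo q$, where $a\in D$. Since $f\neq0$, we have $a\ne0$.

This lift preserves the image of $\xi$. Twisting by $\OO(1)$ and taking global sections, we get $a\phi(\xi)\in\xi D$. Comparison of the first entries shows that $a\phi(\xi)=\xi a$. Thus $\phi(d)=a^{-1}da$ for $d=x,y$, and hence for all $d$. The lift is therefore $d\oo q\mapsto da\oo q$, and $f=r(a^{-1})$.
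\end{proof}

The next lemma uses the lifts of elementary Cremona transformations considered in \cite{Us}.

\begin{lemma}\label{g}
For every $g\in\Cr$ there is an element of $\GG_1$ of type $(\phi,g)$ for some $\phi$. An element of type $(1,g)$ lies in $r(F^*)$.
\end{lemma}

\begin{proof}
Let $V_0$ be the smallest $F$-subalgebra of $V$ which contains $x,y$ and the inverse of each of its elements outside $\ker\rho$. Call $\phi\in\Aut D$ a {\it lift} of $g\in\Cr$ if $\phi(V_0)\subset V_0$ and $\rho\phi=g\rho$ on $V_0$. By minimality of $V_0$ it is enough to check these conditions on $x$ and $y$. A product of lifts is a lift of the product.

By the Noether--Castelnuovo theorem, $\Cr$ is generated by $\mathrm{PGL}_3(F)$ and $(s,t)\mapsto(s^{-1},t^{-1})$. So every $g$ is a product of affine substitutions and of the substitutions $(s^{-1},t)$ and $(s,s^{\pm1}t)$. By (II) the same formulae in $x,y$ define automorphisms of $D$, and these are lifts. Thus every $g$ has a lift $\phi$, and Lemma~\ref{phi} provides $f_g\in\GG_1$ of type $(\phi,g)$.

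Let $f$ have type $(1,g)$. Then $f_gf^{-1}$ has type $(\phi,1)$, so $\phi$ is inner by Lemma~\ref{inner}. Since $\rho$ is invariant under inner automorphisms, $gs=\rho(\phi x)=s$ and $gt=\rho(\phi y)=t$. So $g=1$. By Lemma~\ref{inner} again, $f=r(a)$, and $a$ is central.
\end{proof}

The group $\Gamma$ acts semilinearly on $D$ and $K$, fixing $x,y,s,t$. Hence it acts on $P$, permuting the lattices $P_O$, and acts by conjugation on $\GG_n$, $\Aut M_n(D)$ and $\Cr$. An element of any of these groups is determined by its values on finitely many generators, so it has an open stabilizer.

\begin{proposition}\label{seq}
The two components of the type give exact sequences of discrete $\Gamma$-groups
\begin{gather}
1\to F^*\stackrel{r}{\longrightarrow}\GG_n\to\Aut M_n(D)\to1,\label{s1}\\
1\to\GL_n(D)\stackrel{r}{\longrightarrow}\GG_n\to\Cr\to1 .\label{s2}
\end{gather}
The first extension is central.
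\end{proposition}

\begin{proof}
For $n=1$ this is the content of the three lemmas. In general, $\GG_1$ acts on $P^n$ entrywise and so embeds in $\GG_n$. Every automorphism of $M_n(D)$ is an inner automorphism composed with an automorphism of $D$ applied entrywise. This gives the two surjections.

An element of $\GG_n$ whose automorphism $\phi$ fixes the matrix units commutes with them, and so belongs to $\GG_1$. Thus every $f\in\GG_n$ equals $r(U)f_1$ with $f_1\in\GG_1$. If $f$ has type $(\phi,1)$, then $f_1\in r(D^*)$. If $f$ has type $(1,g)$, then $f\in\GG_1$, and so $f\in r(F^*)$. Finally, the elements of $\GG_n$ are $F$-linear, so $r(F^*)$ is central.
\end{proof}

In particular we have a $\Gamma$-equivariant surjection $\Aut M_n(D)\to\Cr$, whose kernel consists of the inner automorphisms.

\section{Galois cocycles of forms, rational surfaces and Brauer classes}\label{desc}

In this section we prove the classification. All cochains are continuous, and we refer to \cite{Se} for non-abelian cohomology.

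By Galois descent, the forms of degree $n$ are classified by $H^1(\Gamma,\Aut M_n(D))$. The cocycle of a form $E$ is continuous because $x$, $y$ and the matrix units lie in $E\oo_kk'$ for a finite extension $k'/k$. Likewise $H^1(\Gamma,\Cr)$ classifies the fields $K_0/k$ with $K_0\oo_kF\cong K$, that is, the birational classes of geometrically rational surfaces over $k$. We identify $\Br(k)$ with $H^2(\Gamma,F^*)$ by the connecting maps of the extensions $\GL_m(F)\to\mathrm{PGL}_m(F)$.

\begin{definition}
For a form $E$ of degree $n$, let $S(E)$ be the image of its class in $H^1(\Gamma,\Cr)$. Let $\beta(E)\in H^2(\Gamma,F^*)$ be the image of its class under the connecting map of (\ref{s1}).
\end{definition}

Thus $\beta(E)$ is the obstruction to descending the module $P^n$, together with its lattices, to the surface $S(E)$. Both invariants commute with algebraic extensions of $k$.

\begin{theorem}\label{main2}
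The map $E\mapsto(S(E),\beta(E))$ is a bijection from the isomorphism classes of forms which are skew fields onto $H^1(\Gamma,\Cr)\times\Br(k)$. It takes $D_k$ to $(\PP^2,0)$.

Moreover, $\Out_k(E)\cong\Bir_k(S(E))$ for every form $E$.
\end{theorem}

\begin{proof}
The free field has the trivial cocycle, so its invariants are $(\PP^2,0)$. For the remaining assertions we need two lemmas.

\begin{lemma}\label{tensor}
If $A$ is a finite dimensional central simple $k$-algebra, then
$$S(E\oo_kA)=S(E),\qquad\beta(E\oo_kA)=\beta(E)+[A].$$
\end{lemma}

\begin{proof}
Let $A$ have degree $m$, and write $P^{nm}=P^n\oo_FF^m$. The groups $\GG_n$ and $\GL_m(F)$ act on the two factors, the second one through $r$. This gives a $\Gamma$-equivariant homomorphism $\GG_n\times\GL_m(F)\to\GG_{nm}$. It multiplies the central scalars, and the factor $\GL_m(F)$ has trivial image in $\Cr$. It takes lifts of the cocycles of $E$ and $A$ to a lift of the cocycle of $E\oo_kA$. Both formulae follow.
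\end{proof}

\begin{lemma}\label{h90}
For every form $E$ the set $H^1(\Gamma,(E\oo_kF)^*)$ is trivial.
\end{lemma}

\begin{proof}
This set classifies the right $E$-modules $N$ with $N\oo_kF\cong E\oo_kF$. Since $E$ is simple artinian, such a module has the same length as $E$ and is isomorphic to $E$.
\end{proof}

We start with {\it injectivity}. Let $E,E'$ be skew fields with the same invariants. By Lemma~\ref{tensor} we may replace them by matrix rings over them, so that they have the same degree $n$. It is enough to show that these rings are isomorphic.

Let $\phi_\gamma,\phi'_\gamma$ be their cocycles. Since $\Aut M_n(D)\to\Cr$ is onto, we may change $\phi'$ within its class so that the two cocycles have the same image in $\Cr$. Lift them to cochains $c_\gamma,c'_\gamma\in\GG_n$. Since $\beta(E)=\beta(E')$, we may multiply $c'$ by a cochain with values in $F^*$ so that
$$c_\gamma\,{}^\gamma c_\delta=\lambda_{\gamma,\delta}\,c_{\gamma\delta},\qquad
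c'_\gamma\,{}^\gamma c'_\delta=\lambda_{\gamma,\delta}\,c'_{\gamma\delta}$$
with the same central elements $\lambda_{\gamma,\delta}$. By (\ref{s2}), $c'_\gamma=r(U_\gamma)c_\gamma$ with $U_\gamma\in\GL_n(D)$. An element of type $(\phi,g)$ conjugates $r(U)$ to $r(\phi U)$, so the two equalities give
$$U_{\gamma\delta}=U_\gamma\cdot\phi_\gamma(\gamma U_\delta).$$
This says that $U$ is a cocycle in $(E\oo_kF)^*$. By Lemma~\ref{h90}, $U_\gamma=T^{-1}\phi_\gamma(\gamma T)$ for some $T\in\GL_n(D)$. Hence
$$\phi'_\gamma=\Ad U_\gamma\circ\phi_\gamma=(\Ad T)^{-1}\circ\phi_\gamma\circ{}^\gamma(\Ad T),$$
and $E'\cong E$.

Next we prove {\it surjectivity}. Let $g_\gamma\in\Cr$ be a cocycle representing a surface $S$. The set $\Gamma_0=\{\gamma:g_\gamma=1\}$ is an open subgroup, and $g_\delta$ depends only on the coset $\delta\Gamma_0$. Let $n$ be the index of $\Gamma_0$. For each $\delta\in\Gamma/\Gamma_0$ choose $b_\delta\in\GG_1$ with image $g_\delta$. Index the entries of $P^n$ by $\Gamma/\Gamma_0$, and for $\gamma\in\Gamma$ define a bijection $\theta_\gamma$ of $P^n$ by
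$$(\theta_\gamma q)_{\gamma\delta}=b_{\gamma\delta}\,\gamma\,b_\delta^{-1}(q_\delta).$$
Then $\theta_\gamma\theta_{\gamma'}=\theta_{\gamma\gamma'}$, and $\theta_\gamma=\gamma$ on an open subgroup.

The map $c_\gamma=\theta_\gamma\gamma^{-1}$ permutes the entries and applies to them the elements $b_{\gamma\delta}\,{}^\gamma b_\delta^{-1}$ of $\GG_1$. All these elements have the same image $g_{\gamma\delta}\,{}^\gamma g_\delta^{-1}=g_\gamma$ in $\Cr$. By (\ref{s2}) they lie in $r(D^*)b_\gamma$. Therefore $c_\gamma=r(U_\gamma)b_\gamma$ for a monomial matrix $U_\gamma$.

So $c$ is a cocycle in $\GG_n$ lying over $g$. Its image in $\Aut M_n(D)$ defines a form with invariants $(S,0)$. By Lemma~\ref{tensor}, a tensor product with a central simple algebra produces any prescribed Brauer class, and passing to the underlying skew field does not change the invariants. This proves the first part of the theorem.

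\medskip
We turn to the {\it second part}. Let $E$ be any form, and put $S=S(E)$. As (\ref{s1}) is central, $\Aut M_n(D)$ acts on $\GG_n$ by conjugation. So we can twist both sequences by the cocycle of $E$. Denoting the twisted group by $\GG$, we obtain
\begin{gather*}
1\to F^*\to\GG\to\Aut_F(E\oo_kF)\to1,\\
1\to(E\oo_kF)^*\to\GG\to\Aut_F(k(S)\oo_kF)\to1 .
\end{gather*}
Both kernels have trivial $H^1$, by Hilbert's Theorem 90 and Lemma~\ref{h90}. Taking invariants gives $\GG^\Gamma/k^*=\Aut_k(E)$ and $\GG^\Gamma/E^*=\Bir_k(S)$. Since $E^*$ maps onto the inner automorphisms of $E$, we conclude that $\Out_k(E)\cong\Bir_k(S)$.
\end{proof}

\section{Non-rational surfaces give skew fields which are free locally but not globally}\label{appl}

Let $E(S)$ be the skew field with invariants $(S,0)$. We first give a condition under which it becomes the free field itself over $F$, rather than a matrix ring.

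\begin{proposition}\label{index}
Let $S$ be a smooth projective geometrically rational surface over $k$. The degree of $E(S)$ divides the degree of every closed point of $S$.
\end{proposition}

\begin{proof}
Put $E=E(S)$ and let $n$ be its degree. Since $\beta(E)=0$, the cocycle of $E$ lifts to a cocycle in $\GG_n$. This gives an action of $\Gamma$ on $P^n$ with open stabilizers, which permutes the lattices and is semilinear over both $M_n(D)=E\oo_kF$ and $K=k(S)\oo_kF$.

Blowing up a closed point does not change the greatest common divisor of the degrees of closed points. So we may assume that $p$ defines a morphism $\pi:S_F\to\PP^2$. By (H) the action extends to the sheaf $(\pi^*\EE_\xi)^n$.

Take a closed point of degree $d$. The sum of the fibres of this sheaf at the $d$ geometric points above it is an $M_n(D)$-module of length $d$ with a semilinear action of $\Gamma$. It is therefore equal to $N\oo_kF$ for a vector space $N$ over $E$, and $d=n\dim_EN$.
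\end{proof}

\begin{corollary}
Let $k$ be finite. Then $S\mapsto E(S)$ is a bijection between the birational classes of geometrically rational surfaces over $k$ and the isomorphism classes of $k$-algebras $E$ with $E\oo_kF\cong D$. Every form is a matrix ring over one of these.
\end{corollary}

\begin{proof}
We have $\Br(k)=0$. By a theorem of Weil, every smooth projective geometrically rational surface over $k$ has a rational point; see \cite{Ma}. Apply Theorem~\ref{main2} and Proposition~\ref{index}.
\end{proof}

\begin{corollary}
There is a skew field $E$ with centre $\QQ$ which is not a free field, but satisfies $E\oo_\QQ L\cong D_\QQ\oo_\QQ L$ when $L$ is $\QQ(\sqrt{-23})$, a suitable cubic field, $\mathbb R$, or $\QQ_\ell$ for any prime $\ell$.
\end{corollary}

\begin{proof}
Let $C(t)=t^3-t-1$. It is irreducible, with discriminant $a=-23$. Let $S$ be a smooth projective model of the surface
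$$z_1^2-az_2^2=C(t).$$
Such a surface, with $C$ an irreducible cubic whose discriminant $a$ is not a square, is not rational over the ground field \cite{BCSS}.

It becomes rational over any field containing $\sqrt a$. It also becomes rational over any field containing a root $\alpha$ of $C$. Indeed, the discriminant of $C(t)/(t-\alpha)$ is $a$ times a square, so this quadratic is a value of the norm form $z_1^2-az_2^2$. The surface is then birational to $z_1^2-az_2^2=t-\alpha$.

Thus $S$ has points over fields of degrees $2$ and $3$, and $E=E(S)$ has degree one by Proposition~\ref{index}. By Theorem~\ref{main2}, $E\not\cong D_\QQ$. Nor is $E$ free of another rank, since free fields of different ranks over $F$ are not isomorphic \cite{Co}. By the same theorem, $E\oo_\QQ L\cong D_L$ for $L=\QQ(\sqrt a)$ and $L=\QQ(\alpha)$.

It remains to see that every completion of $\QQ$ contains one of these two fields. For $\ell\ne23$ the splitting field of $C$ over $\QQ_\ell$ is unramified. Its Galois group is a cyclic subgroup of $S_3$, so it either fixes a root or consists of even permutations and fixes $\sqrt a$. Modulo $23$ the polynomial $C$ has the simple root $3$, which lifts to $\QQ_{23}$. Finally, $C$ has a real root.
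\end{proof}

The argument of Section~\ref{desc} also applies to a finite group $G$ of $F$-linear automorphisms. Invariants of such groups on free fields are studied in \cite{DV}. Call an action of $G$ on $M_n(D)$ {\it outer} if no element other than $1$ acts by an inner automorphism. Every faithful action on $D$ is outer, because an element of $D$ with a power in $F$ lies in $F$. An outer action defines an embedding $G\to\Cr$ and, by (\ref{s1}), a class in $H^2(G,F^*)$.

\begin{theorem}\label{groups}
Two outer actions of a finite group $G$ on $M_n(D)$ are conjugate if and only if their embeddings in $\Cr$ are conjugate and their classes in $H^2(G,F^*)$ are equal. Every pair consisting of an embedding and a class occurs for some $n$.
\end{theorem}

\begin{proof}
Let $G$ act trivially on the groups of Proposition~\ref{seq}. Then cocycles are homomorphisms, and cohomologous ones are conjugate. We repeat the first part of the proof of Theorem~\ref{main2} with $G$ in place of $\Gamma$, making two changes.

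In Lemma~\ref{tensor} the algebra $A$ is replaced by a projective representation of $G$. Every class in $H^2(G,F^*)$ comes from one, namely the regular representation of a twisted group algebra.

In Lemma~\ref{h90} we use that the skew group ring of an outer action on a simple artinian ring $B$ is simple artinian \cite[Chapter 2]{Mo}. The set $H^1(G,B^*)$ classifies modules over this ring which are free of rank one over $B$. They all have the same length, so they are isomorphic.
\end{proof}

{\bf Remark.} A linear substitution, applied at once to $x,y$ and to $s,t$, acts on the sequence (\ref{res}), since $Q$ and $\OO(-1)$ are $\GL(W)$-equivariant. So linear actions have class zero. By Theorem~\ref{groups}, a faithful action of a finite group on $D$ is linearizable if and only if its class is zero and its embedding in $\Cr$ is conjugate to a linear action on $s,t$.

\medskip
{\bf Remark.} The pair $(S,\beta)$ determines the skew field, and hence its degree, but we have not obtained a closed formula for this degree. Lemma~\ref{tensor} and Proposition~\ref{index} show that it divides the product of the index of $\beta$ and the degree of any closed point of $S$. The restriction to two generators is essential for the method. With more generators the sheaf has rank greater than one, and the proof of Proposition~\ref{rigid} no longer applies.

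\end{document}
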